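\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfQ}{\mathsf{Q}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\mathrm{vir}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[A Short Proof of Bounds for GW Invariants]
{A Short Proof of Bounds for Genus Zero Gromov-Witten Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

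\begin{document}

\begin{abstract}
We give a short proof of McLean's factorial bound on the primary genus zero
Gromov-Witten invariants of a smooth projective variety. The same argument
produces a bound which is exponential in the degree. It follows that the genus
zero primary potential converges near the large radius limit.

The method is to mark the points where a curve meets a fixed hyperplane
arrangement. Siebert's formula for the virtual class can then be written in terms
of globally generated bundles. By positivity it is dominated by one intersection
number on a space of curves in projective space, and we estimate that number with
B\'ezout's theorem.
\end{abstract}

\maketitle

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

The purpose of this paper is to give a short proof of the following theorem of
McLean. Throughout, $\omega$ is the Fubini-Study form in the hyperplane class,
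$|\alpha|_{C^0,\omega}$ is the supremum of the pointwise norm of a form $\alpha$
in the associated metric, and $\deg(\beta):=\int_\beta\omega$.

\begin{theorem}[{\cite[Theorem 1.1]{McLean}}]\label{maintheorem}
Suppose that polynomials of degree at most $\delta_X$ cut out a smooth variety
$X\subset\bP^N$. For every curve class $\beta\in H_2(X;\bZ)$ and all closed
homogeneous forms $\alpha_1,\dots,\alpha_m$ on $X$, the genus zero Gromov-Witten
invariant satisfies
\[
\left|\langle[\alpha_1],\dots,[\alpha_m]\rangle^X_{m,\beta}\right|\leq
m!\left(4952\binom{N+(4\delta_X)^{2^{N-1}}+1}{N}^6(\deg(\beta)+1)\right)!\,
\prod_{j=1}^m|\alpha_j|_{C^0,\omega}.
\]
\end{theorem}

We will deduce this, with $8$ in place of $4952$, from a sharper estimate.

\begin{theorem}\label{exptheorem}
Let $N,k,r\geq1$, and let the smooth variety $X\subset\bP^N$ be the zero scheme of
a section of $\calO(r)^{\oplus k}$. Put $q:=(Nkr+2)\binom{N+1}{2}$ and
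$A:=(2q)^{7k}$. For every $d\geq1$ and all closed homogeneous forms
$\alpha_1,\dots,\alpha_m$ on $X$,
\[
\sum_{\deg(\beta)=d}
\left|\langle[\alpha_1],\dots,[\alpha_m]\rangle^X_{m,\beta}\right|
\leq d^mA^{m+qd}\prod_{j=1}^m|\alpha_j|_{C^0,\omega}.
\]
\end{theorem}

Since $d^m\leq m!\exp(d)$, this bound has the shape $m!\,C^{m+d}$ predicted by
Zinger \cite[Conjecture 1]{Zinger}. Convergence of the potential had been
anticipated by Kontsevich and Manin \cite[Section 4.3]{KM}. Results of this type
are known for toric varieties \cite{Iritani07}, for ambient classes on complete
intersections \cite{Zinger}, for flag varieties \cite{LLYZ} and for GKM manifolds
\cite{Milanov,Iritani26}. For arbitrary $X$, the only earlier bound we know of is
Theorem \ref{maintheorem}, which gives convergence after a Borel transform.
Theorem \ref{exptheorem} makes the transform unnecessary.

\begin{corollary}
Let $\eta_1,\dots,\eta_b$ be closed homogeneous forms representing a basis of
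$H^{\mathrm{even}}(X;\bC)$. For $\tau=\sum_a\tau_a[\eta_a]$ put
$\|\tau\|:=\sum_a|\tau_a|\,|\eta_a|_{C^0,\omega}$. Then
\[
\sum_{\beta\neq0}\sum_{m\geq0}\frac{y^{\deg(\beta)}}{m!}
\langle\tau,\dots,\tau\rangle^X_{m,\beta}
\]
converges absolutely whenever $|y|<A^{-q}\exp(-A\|\tau\|)$.
\end{corollary}
\begin{proof}
Expand in monomials in the $\tau_a$. By Theorem \ref{exptheorem}, the absolute
values of the terms with $\deg(\beta)=d$ add up to at most
$|y|^dA^{qd}\sum_m(dA\|\tau\|)^m/m!=\left(|y|A^q\exp(A\|\tau\|)\right)^d$.
\end{proof}

Here is an outline of the proof of Theorem \ref{exptheorem}. In Section
\ref{sectionmarked} we mark the $qd$ points where a curve in $\bP^N$ meets an
explicit union of $q$ hyperplanes. This gives a generically finite cover $Y$, of
degree $(qd)!$, of the space of stable maps. By the Riemann-Hurwitz formula, the
sections that we need along a curve are determined by their values at the marked
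points. In Section \ref{sectionvirtual} we use this to write the virtual class as
an alternating sum of effective classes. Dropping the signs and adding further
effective classes leaves an integral over $Y$ in which $X$ no longer appears. In
Section \ref{sectionbezout} we bound that integral by $(Ad)^{m+qd}$ using
B\'ezout's theorem. The degree of the cover absorbs the factor $d^{qd}$, which is
why no factorial of $d$ survives. Section \ref{sectionmain} deduces both theorems.

Several ideas here come from \cite{McLean}, although we use none of its results.
They are: starting from Siebert's formula and a sequence such as
\eqref{eqnnormal}; marking the intersections with a divisor to make evaluation of
sections injective; comparing integrals of forms with volumes; and the final
reduction by the divisor equation. Marked points of this kind appear earlier in
\cite{FP} and \cite{CM}. Lemma \ref{lemmasegre} is an instance of the classical
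positivity arguments of \cite[Chapter 12]{Fulton}; compare also
\cite[Proposition 3.1]{EL}. The new step is the comparison in Proposition
\ref{propcomparison}, which takes the place of the $D$-volumes of \cite{McLean}
and the degenerations relating them. We also avoid the hyperbolicity of very
general hypersurfaces, bounds on Castelnuovo-Mumford regularity, and torus
localization.

\section{Notation and Conventions}\label{sectionconventions}

We work over $\bC$ and assume $N\geq1$, as Theorem \ref{maintheorem} is trivial
for a point. Stacks are Deligne-Mumford and Chow groups have rational coefficients
\cite{Vistoli}. We write $X_{m,\beta}$ and $\bP^N_{m,d}$ for the stacks of genus
zero stable maps $u:(\Sigma,p_1,\dots,p_m)\to X$ or $\bP^N$. The stack
$\bP^N_{m,d}$ is smooth, proper and irreducible of dimension $(N+1)(d+1)-4+m$
(see \cite{FP}). A \emph{special point} of $\Sigma$ is a node or a marked point.

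\begin{defn}
A Chow class, possibly of mixed dimension, is \emph{effective} if it is a
non-negative combination of classes of integral closed substacks. We write
$\zeta\leq\zeta'$ if $\zeta'-\zeta$ is effective. For a vector bundle $G$ we put
\[
\sigma(G)=\sum_{j\geq0}\sigma_j(G):=c(G^*)^{-1},\quad\text{so that}\quad
c(G)^{-1}=\sum_{j\geq0}(-1)^j\sigma_j(G).
\]
\end{defn}

The class $\sigma$ is multiplicative in exact sequences. If $G\neq0$ and $p$ is
the projection from the bundle $\bP(G^*)$ of lines in $G^*$, then by
\cite[Chapter 3]{Fulton}
\begin{equation}\label{eqnsigma}
\sigma(G)\cap\zeta=\sum_{j\geq0}p_*\left(c_1(\calO(1))^j\cap p^*\zeta\right).
\end{equation}
We will use three more standard facts.
\begin{enumerate}
\item[(F1)] If $G$ is globally generated, then cap product with $c_j(G)$ or
$\sigma_j(G)$ preserves effectivity \cite[Example 12.1.7]{Fulton}. This passes to
stacks by the projection formula, since every integral stack has a finite cover by
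a variety \cite[Th\'eor\`eme 16.6]{LMB}.

\item[(F2)] Let $Z$ be a closed substack of a reduced pure dimensional stack $Y$.
The Segre class $s(Z,Y)$ is the sum of the classes $s(Z\cap Y_i,Y_i)$ over the
irreducible components $Y_i$. If $Y$ is integral, then $s(Y,Y)=[Y]$, and for
$Z\neq Y$ we have $s(Z,Y)=b_*((1+\Delta)^{-1}\cap[\Delta])$, where $b$ is the
blowup along $Z$ and $\Delta$ is its exceptional divisor. If $M$ is integral and
$g:Y\to M$ is proper, generically finite and surjective on each component, then
$g_*s(g^{-1}Z_0,Y)=\deg(g)\,s(Z_0,M)$ for each closed substack $Z_0\subset M$.
See \cite[Section 4.2]{Fulton}; the proofs apply unchanged to stacks.

\item[(F3)] (B\'ezout.) In affine or projective space, an irreducible component of
codimension $c$ of the common zero set of polynomials of degree at most $\delta$
has degree at most $\delta^c$. (Apply \cite[Example 12.3.1]{Fulton} to $c$ general
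combinations of the polynomials.)
\end{enumerate}

\begin{lemma}\label{lemmavolume}
Let $\zeta$ be an effective class on a proper stack with morphisms
$\ev_1,\dots,\ev_m$ to $X$, and let $\alpha_1,\dots,\alpha_m$ be closed
homogeneous forms on $X$. Then
\[
\left|\int_\zeta\prod_{j=1}^m\ev_j^*[\alpha_j]\right|\leq
\prod_{j=1}^m|\alpha_j|_{C^0,\omega}\cdot
\int_\zeta\exp\Big(\sum_{j=1}^m\ev_j^*[\omega]\Big).
\]
\end{lemma}
\begin{proof}
After pushing forward we may assume that $\zeta$ is the class of a subvariety
$B\subset X^m$. In the product metric, the pointwise norm of
$\alpha_1\times\dots\times\alpha_m$ is the product of the pointwise norms of its
factors. By Wirtinger's theorem, the integral on the right is the volume of the
smooth locus of $B$.
\end{proof}

\section{Curves with Many Marked Points}\label{sectionmarked}

In Sections \ref{sectionmarked}--\ref{sectionbezout} we keep the notation of
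Theorem \ref{exptheorem} and fix $m\geq0$ and $d\geq1$. Let
$T:=\calO_{\bP^N}(r)^{\oplus k}$ and let $F$ be a section of $T$ with zero scheme
$X$. It makes the conormal bundle of $X$ a quotient of $T^*|_X$, so the normal
bundle $NX$ sits in an exact sequence of vector bundles
\begin{equation}\label{eqnnormal}
0\to NX\to T|_X\to W\to0.
\end{equation}
All three are globally generated, $NX$ being a quotient of the tangent bundle of
$\bP^N$.

Put $t:=Nkr+2$ and $n:=m+qd$. Let $D\subset\bP^N$ be the divisor of
\[
\Phi:=\prod_{0\leq i<j\leq N}(x_i^t-x_j^t).
\]
It is a union of $q$ distinct hyperplanes. Note that $q\geq r+2\geq3$ and
$q\geq N+1$.

\begin{defn}
Let $Y^\circ\subset\bP^N_{n,d}$ be the locus of maps with smooth domain such that
$u^*D=p_{m+1}+\dots+p_n$. Let $Y$ be its closure, with the reduced structure. Put
$M:=\bP^N_{m,d}$ and let $g:Y\to M$ forget the last $qd$ marked points.
\end{defn}

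The maps with smooth domain for which $u^*D$ is a reduced divisor missing
$p_1,\dots,p_m$ form a dense open substack of $M$. Over it, $Y^\circ$ is the
\'etale cover given by the orderings of $u^*D$. Hence $Y$ has pure dimension, each
of its components maps onto $M$, and $\deg(g)=(qd)!$. As $n\geq3$, the points of
$Y^\circ$ have no automorphisms, and $Y^\circ$ is a smooth scheme.

\begin{lemma}\label{lemmaspecial}
Let $u:\Sigma\to\bP^N$ be a point of $Y$, and let $\Sigma_0$ be an irreducible
component of $\Sigma$ on which $u$ has degree $d_0$. Then $\Sigma_0$ contains at
least $krd_0+2$ special points.
\end{lemma}
\begin{proof}
If $d_0=0$ this follows from stability, so let $d_0>0$. Choose $i$ such that
$u^*x_i$ is not identically zero on $\Sigma_0$. It has $d_0$ zeros there, counted
with multiplicity, and at each of them some other coordinate is non-zero. Counting
poles, we find that one of the $N$ rational functions $\phi=u^*(x_j/x_i)$, $j\neq i$,
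on $\Sigma_0\cong\bP^1$ has degree $d_1\geq d_0/N$. By the Riemann-Hurwitz formula,
the number of points $y\in\Sigma_0$ with $\phi(y)^t=1$ is at least
\[
td_1-(2d_1-2)=Nkrd_1+2\geq krd_0+2.
\]

It remains to show that such a point $y$ is marked if it is not a node. The linear
form $\lambda:=x_j-\phi(y)x_i$ divides $\Phi$, and $u^*\lambda$ has an isolated
zero at $y$. Choose a family $(u_\epsilon)$ in $Y$ over a disc, with $u_0=u$ and
$u_\epsilon\in Y^\circ$ for $\epsilon\neq0$. The family of domains is a product
near $y$, so by Hurwitz's theorem $y$ is a limit of zeros of $u_\epsilon^*\lambda$.
These zeros are marked points, and therefore so is $y$.
\end{proof}

\begin{defn}
Let $G$ be a globally generated bundle on $\bP^N$ or on $X$. Consider a family of
genus zero stable maps to the same space, with projection $\pi$ and map $u$. On
the base of the family we define
\[
\sfS(G):=\pi_*u^*G,\qquad \sfE(G):=\bigoplus_i\ev_i^*G,\qquad
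\sfQ(G):=\operatorname{coker}(\sfS(G)\to\sfE(G)),
\]
where the sum runs over all marked points and the arrow is evaluation.
\end{defn}

We have $H^1(\Sigma,u^*G)=0$, because $u^*G$ is a quotient of a trivial bundle on
a genus zero curve. So $\sfS(G)$ is a vector bundle, it commutes with base change,
and $\sfS$ takes \eqref{eqnnormal} to an exact sequence. It is also compatible with
pullback by forgetful maps, which contract only rational components on which $u$ is
constant. The sheaves $\sfE(G)$ and $\sfQ(G)$ are globally generated.

The maps which factor through $X$ form the closed substack
$\bigsqcup_{\deg(\beta)=d}X_{m,\beta}$ of $M$. This is the zero scheme of the
section of $\sfS(T)$ induced by $F$. Let $\iota:Z\hookrightarrow Y$ be its scheme
theoretic preimage under $g$.

\begin{lemma}\label{lemmainjective}
The evaluation maps $\sfS(T)\to\sfE(T)$ on $Y$ and $\sfS(W)\to\sfE(W)$ on $Z$ are
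injective on every fiber. Hence $\sfQ(T)$ and $\sfQ(W)$ are globally generated
vector bundles on $Y$ and $Z$ respectively, and $Z$ is the zero scheme of a
section of $\sfE(T)$.
\end{lemma}
\begin{proof}
Let $G$ be $T$ or $W$, and suppose that $0\neq v\in H^0(\Sigma,u^*G)$ vanishes at
all marked points. The components on which $v$ is not identically zero span a
forest in the dual tree of $\Sigma$. So one of them, say $\Sigma_0$ of degree
$d_0$, meets at most one of the others. Then $v$ vanishes at all but at most one of
the special points of $\Sigma_0$, and by Lemma \ref{lemmaspecial} it has more than
$krd_0$ zeros there.

On the other hand, all terms of \eqref{eqnnormal} are globally generated. So
$u^*G|_{\Sigma_0}$ is a sum of line bundles of non-negative degrees, with total
degree at most $\deg(u^*T|_{\Sigma_0})=krd_0$. This forces $v|_{\Sigma_0}=0$, a
contradiction.
\end{proof}

\section{Bounds for the Virtual Fundamental Class}\label{sectionvirtual}

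\subsection{Segre Classes of Zero Schemes}

We have just presented $Z$ as the zero scheme of a section of a globally generated
bundle. This controls its Segre class, however singular $Z$ may be.

\begin{lemma}\label{lemmasegre}
Let $E$ be a globally generated bundle on a reduced pure dimensional stack $Y$, and
let $\iota:Z\hookrightarrow Y$ be the zero scheme of a section. Then the class
$\gamma:=c(E)\cap s(Z,Y)$ is effective on $Z$, and $\iota_*\gamma\leq c(E)\cap[Y]$.
\end{lemma}
\begin{proof}
By (F2) we may assume that $Y$ is integral. If $Z=Y$ then $\gamma=c(E)\cap[Y]$ and
(F1) applies. Otherwise let $b:\widetilde Y\to Y$ be the blowup along $Z$, with
exceptional divisor $\Delta$. The section embeds $\calO(\Delta)$ as a subbundle of
$b^*E$. The quotient $K$ is globally generated and $c(b^*E)=(1+\Delta)c(K)$.
Therefore
\[
\gamma=b_*(c(K)\cap[\Delta]),\qquad
c(E)\cap[Y]-\iota_*\gamma=b_*(c(K)\cap[\widetilde Y]).
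\]
Both classes are effective by (F1).
\end{proof}

\subsection{Comparison with an Ambient Integral}

Siebert's formula \cite[Introduction and Section 4]{Siebert} states that
\begin{equation}\label{eqnsiebert}
[X_{m,\beta}]^{\vir}=
\left\{c(\sfS(NX))\cap s(X_{m,\beta},M)\right\}_{\mathrm{vdim}},
\end{equation}
where the braces select the part of dimension $c_1(X)\cdot\beta+\dim X-3+m$. In
\cite{Siebert} the Chern class appears as that of the tangent bundle of $M$ minus
the virtual tangent bundle of $X_{m,\beta}$. This difference is $\sfS(NX)$ by the
normal bundle sequence of $X$.

From now on we write $E:=\sfE(T)$ and $Q:=\sfQ(T)$. These are bundles on $Y$ which
do not depend on the section $F$.

\begin{prop}\label{propcomparison}
For all closed homogeneous forms $\alpha_1,\dots,\alpha_m$ on $X$,
\[
(qd)!\sum_{\deg(\beta)=d}
\left|\langle[\alpha_1],\dots,[\alpha_m]\rangle^X_{m,\beta}\right|\leq
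\prod_{j=1}^m|\alpha_j|_{C^0,\omega}\cdot\int_Y\sigma(Q\oplus E^{\oplus3}).
\]
\end{prop}
\begin{proof}
By Lemmas \ref{lemmainjective} and \ref{lemmasegre}, the class
$\gamma:=c(E)\cap s(Z,Y)$ is effective and $\iota_*\gamma\leq c(E)\cap[Y]$. On $Z$
we have subbundles $\sfS(NX)\subset\sfS(T)|_Z\subset E|_Z$. The quotient
$R:=E|_Z/\sfS(NX)$ is globally generated, and
\begin{equation}\label{eqnalternating}
c(\sfS(NX))\cap s(Z,Y)=c(R)^{-1}\cap\gamma=\sum_j(-1)^j\sigma_j(R)\cap\gamma.
\end{equation}
By \eqref{eqnsiebert} and (F2), the class $(qd)!\,[X_{m,\beta}]^{\vir}$ is obtained
by taking the part of \eqref{eqnalternating} of the virtual dimension on the open
and closed substack $g^{-1}(X_{m,\beta})\subset Z$, and pushing it forward by $g$.
Each $\sigma_j(R)\cap\gamma$ is effective by (F1). Put $h_i:=\ev_i^*c_1(\calO(1))$
and $h:=h_1+\dots+h_m$. Applying Lemma \ref{lemmavolume} term by term shows that
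the left-hand side of the proposition is at most
$I\prod_j|\alpha_j|_{C^0,\omega}$, where
\[
I:=\int_\gamma\exp(h)\,\sigma(R).
\]

The bundle $R$ is defined only on $Z$, so we add a complement to it. By Lemma
\ref{lemmainjective}, $R':=\sfQ(W)\oplus\sfE(NX)$ is a globally generated bundle on
$Z$. Applying $\sfS$ and $\sfE$ to \eqref{eqnnormal} gives, in the $K$-theory of
$Z$,
\[
R+R'=E-\sfS(NX)+\sfE(W)-\sfS(W)+\sfE(NX)=2E-\sfS(T)=Q+E.
\]
Since $\sigma_0(R')=1$, two applications of (F1) now yield
\[
I\leq\int_\gamma\exp(h)\,\sigma(R)\sigma(R')
=\int_{\iota_*\gamma}\exp(h)\,\sigma(Q\oplus E)
\leq\int_Y\exp(h)\,c(E)\,\sigma(Q\oplus E).
\]
As power series in $h_1,\dots,h_n$, both $\exp(h)$ and $c(E)=\prod_i(1+rh_i)^k$
have non-negative coefficients which are at most those of
$\sigma(E)=\prod_i(1-rh_i)^{-k}$. Monomials in the $h_i$ preserve effectivity, so
the last integral is at most $\int_Y\sigma(Q\oplus E^{\oplus3})$.
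\end{proof}

\section{Coarse Bounds in Projective Space}\label{sectionbezout}

The integral in Proposition \ref{propcomparison} counts points lying over
$Y^\circ$, where curves are given by polynomials. We can therefore bound it by
writing down equations.

\begin{prop}\label{propbezout}
We have $\int_Y\sigma(Q\oplus E^{\oplus3})\leq(Ad)^n$.
\end{prop}
\begin{proof}
The bundle $G:=Q\oplus E^{\oplus3}$ is a quotient of
\[
E^{\oplus4}=\bigoplus_{a=1}^{4k}\bigoplus_{i=1}^n\ev_i^*\calO(r).
\]
So every array $(P_{ai})$ of forms of degree $r$ on $\bP^N$ gives a section of
$\calO(1)$ on $\bP(G^*)$, and these sections have no common zero. Choose
$\ell:=\dim\bP(G^*)$ general arrays. Their common zero scheme $\Lambda$ misses the
lower dimensional locus over $Y-Y^\circ$, and it is finite and reduced by Bertini's
theorem. By \eqref{eqnsigma}, our integral is the number of points $|\Lambda|$.

We describe a point of $Y^\circ$ by the coordinates $z_1,\dots,z_n\in\bC$ of its
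marked points and a tuple $f=(f_0,\dots,f_N)$ of polynomials of degree at most $d$
in one variable $z$. The tuple $f$ trivializes $u^*\calO(r)$ over $\bC$. In this
trivialization a form $P$ pulls back to $P(f(z))$, and $H^0(u^*\calO(r))$ has basis
$1,z,\dots,z^{rd}$. A vector of $G^*$ is then an array $\xi=(\xi_{ai})\in\bC^{4kn}$
whose first $k$ rows annihilate the values of this basis at the marked points. So
the points of $\Lambda$ satisfy
\begin{align*}
\Phi(f(z_i))&=0 &&\text{for } m<i\leq n,\\
\textstyle\sum_i\xi_{ai}z_i^j&=0 &&\text{for } 1\leq a\leq k,\ 0\leq j\leq rd,\\
\textstyle\sum_{a,i}\xi_{ai}P_{ai}(f(z_i))&=0
&&\text{for each of the $\ell$ chosen arrays.}
\end{align*}
To remove the freedom of reparameterizing the domain and rescaling $f$ and $\xi$, we
add five affine linear equations. We assign general values to $z_1,z_2,z_3$, and we
set a general linear form in $f$ and a general linear form in $\xi$ equal to $1$.

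As $\Lambda$ is finite, each of its points now gives exactly one solution. This
solution lies in the open set where the $z_i$ are distinct and $f$ defines a map $u$
of degree $d$ with image not contained in $D$. Conversely, every solution in this
open set comes from a point of $\Lambda$, because the divisor $u^*D$ of degree $qd$
then contains the $qd$ distinct points $z_{m+1},\dots,z_n$. So our system has at
least $|\Lambda|$ isolated solutions.

Besides $z_1,\dots,z_n$ there are $L:=(N+1)(d+1)+4kn$ unknowns $w_1,\dots,w_L$,
namely the coefficients of $f$ and the entries of $\xi$. Since $q\geq r+1$, each
equation has degree at most $qd$ in the $z_i$ and at most $q$ in the $w_j$.
Substitute $w_j=c_j+v_j^d$ with general constants $c_j$. All equations now have
total degree at most $2qd$, and each isolated solution is replaced by $d^L$ isolated
solutions. By (F3) we get $d^L|\Lambda|\leq(2qd)^{n+L}$, that is,
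\[
|\Lambda|\leq(2q)^{n+L}d^n.
\]
Finally $(N+1)(d+1)\leq2qd\leq2n$, so $n+L\leq(4k+3)n\leq7kn$.
\end{proof}

\section{Main Argument}\label{sectionmain}

\begin{proof}[Proof of Theorem \ref{exptheorem}]
As $q\geq3$, we have $(qd)!\geq(qd/3)^{qd}\geq d^{qd}$. Hence
$(Ad)^{m+qd}/(qd)!\leq d^mA^{m+qd}$, and the theorem follows from Propositions
\ref{propcomparison} and \ref{propbezout}.
\end{proof}

All that is left is to put this estimate into the form stated by McLean.

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Put $r:=(4\delta_X)^{2^{N-1}}+1$, $k:=\binom{N+r}{N}$ and $d:=\deg(\beta)$. We will
show that
\begin{equation}\label{eqnfinal}
\left|\langle[\alpha_1],\dots,[\alpha_m]\rangle^X_{m,\beta}\right|\leq
m!\,\big(8k^6(d+1)\big)!\,\prod_{j=1}^m|\alpha_j|_{C^0,\omega}.
\end{equation}
We may assume that $X_{m,\beta}$ is non-empty.

By (F3), $\deg X\leq\max(1,\delta_X^N)\leq r$. The forms of degree $r$ vanishing on
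$X$ define it as a scheme. This is immediate if the given polynomials do so. If they
only define $X$ as a set, it follows from Mumford's theorem that a smooth projective
variety $X$ is cut out as a scheme by forms of degree $\deg X$
\cite[Section 1]{Mumford}. Since $k=\dim H^0(\calO_{\bP^N}(r))$, Theorem
\ref{exptheorem} applies with these values of $r$ and $k$. From $r\leq k$ and
$2\leq N+1\leq k$ we get $Nkr+2\leq k^3$, and so $2q\leq k^5$.

If $d=0$, the invariant vanishes unless $m=3$, when it equals
$\int_X\alpha_1\wedge\alpha_2\wedge\alpha_3$. Then \eqref{eqnfinal} follows from
Lemma \ref{lemmavolume}, since $\int_X\exp(3\omega)\leq\exp(3)\deg X\leq21k$.

Now let $d\geq1$. The virtual class is compatible with forgetting a marked point
\cite{Behrend}. So the invariant vanishes if some $\alpha_j$ has degree $0$ or $1$,
and an insertion of degree $2$ can be removed at the cost of the factor
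$\int_\beta\alpha_j$. This factor has absolute value at most
$d\,|\alpha_j|_{C^0,\omega}$ by Lemma \ref{lemmavolume}. We are left with $m'$
insertions of degree at least $3$, and their invariant vanishes unless
$3m'\leq2\dim\bP^N_{m',d}$. We may thus assume that
$m'\leq2(N+1)(d+1)\leq4kd$, which gives $m'+qd\leq k^5d$.

By Theorem \ref{exptheorem} applied to these $m'$ insertions, the left-hand side of
\eqref{eqnfinal} is at most $\prod_j|\alpha_j|_{C^0,\omega}$ times
\[
d^{m-m'}d^{m'}(2q)^{7k(m'+qd)}\leq m!\exp(d)\,(k^5)^{7k^6d}
\leq m!\,(k^5)^{8k^6d}\leq m!\,(k^5+8k^6d)!,
\]
where the last step is the inequality $a^b\leq(a+b)!$. This proves
\eqref{eqnfinal}.
\end{proof}

\end{document}
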